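\documentclass[12pt,a4paper]{article}
\usepackage{a4wide,amsfonts,amsmath,amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{defi}[prop]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\X}{{\bf X}}
\newcommand{\G}{{\bf G}}
\newcommand{\N}{{\bf N}}
\newcommand{\e}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fin}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
{\Large\bf A dimension-free invariance principle\\ under the total variation distance}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\noindent{\bf Abstract}:
Nourdin and Poly proved a total variation invariance principle for one real polynomial in independent variables satisfying Doeblin's condition. We prove such a principle for polynomial maps from $\R^n$ to $\R^k$, with constants that depend neither on $n$ nor on $k$. It applies when the Gram matrix of the gradients is close to the identity in a Schatten norm, even if the law of the map is far from Gaussian. We also prove that the fourth moment theorem holds in total variation with a constant independent of the dimension, on Wiener chaos and for homogeneous sums. Sharp thresholds follow, without log-concavity and without logarithmic losses. The off-diagonal inner products of $\ell$ random vectors of $\R^M$ are asymptotically independent Gaussian variables if and only if $M\gg\ell^3$. When the entries have a nonzero third moment, the joint law of these products is universal if and only if $M\gg\ell^2$. A typical $k$-dimensional marginal of the cube of $\R^n$ is asymptotically Gaussian if and only if $k\ll n^{3/4}$.}

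\section{Introduction and main results}

Let $\X=(X_1,\ldots,X_n)$ have independent coordinates with a common law $\mu$, centered and of variance one, and let $\G=(G_1,\ldots,G_n)$ have independent coordinates with the standard Gaussian law $\gamma$. For random vectors $U,V$, put $d_{TV}(U,V)=\sup_A|P(U\in A)-P(V\in A)|$. By a theorem of Prohorov \cite{Pro}, $(X_1+\ldots+X_n)/\sqrt n$ tends to $\gamma$ in this distance exactly when some convolution power of $\mu$ is not singular. Nourdin and Poly \cite{NP} went from sums to polynomials, by strengthening the invariance principle of Mossel, O'Donnell and Oleszkiewicz \cite{MOO}. We recall their result for the class of laws used in this paper; they also allow non-identical laws with only $2+\epsilon$ moments.

\begin{defi}
A law $\mu$ is {\bf admissible} if it is centered, has variance one and finite moments of all orders, and dominates a positive multiple of the Lebesgue measure on some interval (Doeblin's condition).
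\end{defi}

\begin{thm}[Nourdin, Poly]\label{np}
Let $\mu$ be admissible, and let $Q_n:\R^n\to\R$ be homogeneous multilinear polynomials of fixed degree and of variance one, with $\max_iE[\partial_iQ_n(\X)^2]\to0$. Then $d_{TV}(Q_n(\X),Q_n(\G))\to0$.
\end{thm}

How many polynomials can be observed together before the law of the inputs becomes visible? In other words, what happens for $Q:\R^n\to\R^k$ when $k$ grows with $n$? This is the form in which the problem arises in high-dimensional statistics and convex geometry. A bound in total variation then says that no test at all can tell $Q(\X)$ from $Q(\G)$.

The methods behind Theorem \ref{np} and its quantitative versions \cite{BC,KZ} rest on the Carbery--Wright inequality. For vectors, this inequality is applied to a determinant whose degree is proportional to $k$, so that the exponents deteriorate with $k$. The difficulty is already present for Gaussian inputs. The multivariate fourth moment theorem \cite{NuP,PT} has a dimension-free form in the quadratic Wasserstein distance \cite{NR,LNP}. In total variation, the bounds of Nourdin, Peccati and Swan \cite{NPS} and of Herry, Malicet and Poly \cite{HMP} are for fixed $k$, and the HSI inequality of \cite{LNP} involves a logarithm of the Fisher information. For Wishart matrices, the sharp threshold is known for Gaussian entries \cite{BDER,JL}. Bubeck and Ganguly \cite{BG} reached it up to logarithms for log-concave entries, and Fang and Koike \cite{FK} treated general entries in the Wasserstein distance. See also \cite{Mik} for tensors, and \cite{Kla} for marginals of log-concave measures.

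Let us now describe our setting. Let $Q:\R^n\to\R^k$ be multilinear (that is, affine in each variable) and of degree at most $d$. Set
\[
v_i=\partial_iQ\in\R^k,\qquad J=(v_1,\ldots,v_n)\in\R^{k\times n},\qquad \Gamma=JJ^T=\sum_iv_iv_i^T .
\]
An invertible linear change of the output does not affect total variation, so one is free to normalize $E[\Gamma]=I$. For $t\in[0,1]$, let $E_t$ denote the expectation when the inputs are independent with law $\mu_t=(1-t)\mu+t\gamma$. For integers $m\geq3$ and $q\geq1$, define
\begin{eqnarray}
\e_m(Q)^2&=&\sup_{0\leq t\leq1}E_t\Big[\sum_{i,j}\langle v_i,v_j\rangle^m+\sum_{i,j}\langle v_i,v_j\rangle^{m+1}+\sum_i|v_i|^{2m}\Big],\label{eps}\\
\rho_q(Q)&=&\sup_{0\leq t\leq1}E_t\big[\tr(\Gamma-I)^{2q}\big].\label{rho}
\end{eqnarray}
The three sums in (\ref{eps}) are nonnegative, since $\sum_{i,j}\langle v_i,v_j\rangle^r=|\sum_iv_i^{\otimes r}|^2$. The quantity $\e_m$ takes the place of the maximal influence. Here is our main result.

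\begin{thm}\label{main}
Let $\mu$ be admissible, and let $m\geq3$ be such that $\mu$ and $\gamma$ have the same moments of order less than $m$ (the value $m=3$ is always allowed). For all $d,q\geq1$ there is a constant $C=C(\mu,m,d,q)$ such that, for all $n$ and $k$ and every multilinear $Q:\R^n\to\R^k$ of degree at most $d$,
\[
d_{TV}(Q(\X),Q(\G))\leq C\big(\e_m(Q)+\rho_q(Q)\big).
\]
\end{thm}

Since $q$ is arbitrary, the smallness of $\rho_q$ asks for little more than $\Gamma\approx I$ in operator norm. For growing $k$ this is much weaker than asymptotic normality, as Corollary \ref{wishart} will show. For fixed $k$ and homogeneous $Q$ it does force a Gaussian limit, so Theorem \ref{main} does not contain the non-central case of Theorem \ref{np}.

Our second result is a fourth moment theorem. From now on, $\N$ is a standard Gaussian vector of $\R^k$. For a centered random vector $F$ of $\R^k$ with identity covariance, put
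\[
\Delta(F)=E|F|^4-E|\N|^4=E|F|^4-k(k+2).
\]

\begin{thm}\label{fourth}
\begin{itemize}
\item[(a)] Let $F=(F_1,\ldots,F_k)$ have identity covariance, each $F_a$ belonging to a Wiener chaos of order $d_a\in\{1,\ldots,d\}$. Then
\[
d_{TV}(F,\N)\leq C(d)\sqrt{\Delta(F)}.
\]
\item[(b)] Let $\mu$ be admissible, and let $Q:\R^n\to\R^k$ be multilinear and homogeneous of degree $d\geq2$, with identity covariance. Then
\[
d_{TV}(Q(\X),\N)\leq C(\mu,d)\sqrt{\Delta(Q(\G))}.
\]
\end{itemize}
\end{thm}

Part (b) is a dimension-free form of the universality of Wiener chaos, found in \cite{NPR} and brought to total variation in \cite{NP}. To our knowledge, part (a) is new as well.

We give two applications, in which the bounds are sharp. The first one is a high-dimensional version of Prohorov's theorem.

\begin{cor}\label{linear}
Let $\mu\neq\gamma$ be admissible, and let $m$ be the order of the first moment at which $\mu$ and $\gamma$ differ. Let $A$ be a $k\times n$ matrix with orthonormal rows, and set $\Pi=A^TA$ and $S=\sum_{i,j}\Pi_{ij}^m$.
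\begin{itemize}
\item[(a)] If $m$ is even then, for every $\kappa>1$,
\[
c(\mu,\kappa)\min(1,S)^{\kappa/2}\leq d_{TV}(A\X,\N)\leq C(\mu)\sqrt S .
\]
In particular, the distance tends to zero if and only if $S\to0$.
\item[(b)] Let $m$ be of either parity, let the row space of $A$ be uniformly distributed, and let $n\to\infty$. The distance $d_{TV}(A\X,\N)$, computed for fixed $A$, tends to zero in probability if and only if $k=o(n^{1-1/m})$.
\end{itemize}
\end{cor}

For the uniform law on a cube, $m=4$ and the critical dimension is $n^{3/4}$.

The second application concerns Wishart matrices. For an $\ell\times M$ array $x=(x_{al})$, let
\[
W(x)=\Big(\frac1{\sqrt M}\sum_{l=1}^Mx_{al}x_{bl}\Big)_{1\leq a<b\leq\ell}\in\R^k,\qquad k=\binom\ell2 .
\]

\begin{cor}\label{wishart}
Let $\mu$ be admissible, let $\X$ and $\G$ be $\ell\times M$ arrays as above, and let $\ell\geq3$.
\begin{itemize}
\item[(a)] One has $d_{TV}(W(\X),\N)\leq C\sqrt{\ell^3/M}$. This distance tends to zero if and only if $\ell^3/M\to0$.
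\item[(b)] One has $d_{TV}(W(\X),W(\G))\leq C\sqrt{\ell^2/M}$. If $E[X_1^3]\neq0$, this distance tends to zero if and only if $\ell^2/M\to0$.
\item[(c)] If $\mu$ and $\gamma$ have the same moments of order less than $m$, then
\[
d_{TV}(W(\X),W(\G))\leq C\big(\ell^{\frac{m+1}{m-1}}/M\big)^{\frac{m-2}2}.
\]
\end{itemize}
\end{cor}

Part (a) removes both the log-concavity assumption and the logarithmic factors from the total variation theorem of \cite{BG}. Part (b) exhibits a second phase transition. For $\ell^2\ll M\ll\ell^3$, the vector $W(\X)$ is not asymptotically Gaussian, and yet its whole law has forgotten $\mu$. We do not claim that the threshold in (c) is sharp for $m\geq4$.

A few words on the method. As in \cite{NP,BC}, we split off a uniform component from each input and integrate by parts with respect to it. Three further points make the bound dimension-free. First, the errors of Lindeberg's replacement are kept together in the tensors $\sum_iv_i^{\otimes r}$ instead of being estimated one at a time; compare the higher-order Stein kernels of \cite{Fat} for the Wasserstein distance. Second, differentiating a matrix-valued polynomial costs only a constant in operator norm, so that integration by parts is bounded on tensors with their Euclidean norm. Third, we localize on a polynomial which is small with high probability, and never estimate a determinant.

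Section 2 contains the auxiliary lemmas and the proofs of Theorem \ref{fourth} and of the two corollaries, taking Theorem \ref{main} for granted. Theorem \ref{main} is proved in Section 3, from the lemmas of Section \ref{sec-lem} only.

\section{Proofs of the results other than Theorem \ref{main}}

Constants $c,C$ may change from line to line. They never depend on $n$, $k$, $t$ or $Q$. We write $|\cdot|$ for the Euclidean norm of a vector or tensor, $\|\cdot\|$ for the operator norm, and $\|\cdot\|_p$ for the $L^p$ norm. Unless otherwise stated, matrices carry the operator norm. A tensor is regarded as a matrix with one column.

\subsection{Preliminary lemmas}\label{sec-lem}

Choose a compact interval, with uniform law $\upsilon$, and $c_0\in(0,1/2)$ such that both $\mu$ and $\gamma$ dominate $2c_0\upsilon$. Then
\[
\mu_t=c_0\upsilon+(1-c_0)\lambda_t,
\]
where $\lambda_t$ is a probability measure, affine in $t$, with $\lambda_t\geq c_0\upsilon$. Let $\pi_t$ be the law of $\omega=(\zeta,g,y)$, where $\zeta\sim\mathcal B(c_0)$, $g\sim\gamma$ and $y\sim\lambda_t$ are independent. Let $u$ be the affine image of the Gaussian distribution function for which $u(g)\sim\upsilon$. It is analytic, and it is bounded together with each of its derivatives. Given independent copies $\omega_1,\ldots,\omega_n$ of $\omega$, which we call sites, the variables
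\begin{equation}\label{split}
z_i=\zeta_iu(g_i)+(1-\zeta_i)y_i
\end{equation}
are independent with law $\mu_t$. We write $E_i$ for the integration in $\omega_i$.

Fix an integer $K$. Let $\cE$ be the finite-dimensional space spanned by the functions $(1-\zeta)y^a$, $0\leq a\leq K$, and by the products of $\zeta$ with the monomials of degree at most $K$ in $u(g),\ldots,u^{(K)}(g)$. A {\bf site polynomial} of order $K$ is a linear combination, with coefficients in a finite-dimensional normed space, of products $\prod_{i\in S}\varphi_i(\omega_i)$ with $|S|\leq K$ and $\varphi_i\in\cE$. Polynomials of bounded degree in the $z_i$ are site polynomials of bounded order, and this class is stable under products and derivatives. If $P$ takes values in the operators from $V$ to $V'$, then $DP$ denotes the operator
\[
DP:V\to V'\otimes\R^n,\qquad x\mapsto\sum_i\Big(\frac{\partial P}{\partial g_i}\,x\Big)\otimes{\bf e}_i,
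\]
where $({\bf e}_i)$ is the canonical basis. If $L$ acts on $\cE$, then $L_i$ denotes its action on the site $i$.

We shall use Markov's inequality in the following form: a polynomial $h$ of degree at most $K$, with values in a normed space, satisfies $\|h'(0)\|\leq2K^2\sup_{[0,1]}\|h\|$.

\begin{lemma}\label{poly}
Let $P$ be a site polynomial of order $K$ and let $p\geq2$. The following bounds hold with constants depending only on $\mu$, $K$ and $p$, and in (b) on a bound for $L$.
\begin{itemize}
\item[(a)] If $P$ is tensor-valued, $\|P\|_p\leq C\|P\|_1$.
\item[(b)] If $P$ is real and $L:\cE\to\cE$ is linear with $L1=0$, then $\sum_i\|L_iP\|_2^2\leq C\|P\|_2^2$. If moreover the range of $L$ is centered, then $\|\sum_iL_iP\|_2\leq C\|P\|_2$.
\item[(c)] If $P$ is matrix-valued, $\|DP\|_p\leq C\|P\|_p$.
\item[(d)] Freezing one variable $y_i$ at a value $y$ multiplies $\|P\|_p$ by at most $C(1+|y|)^K$.
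\end{itemize}
Properties (a) and (c) also hold for ordinary polynomials of degree at most $K$ in $(g_1,\ldots,g_n)$.
\end{lemma}

\noindent{\it Proof}. Let $\pi_*$ be the law of $\omega$ when $y\sim\upsilon$. We have $\pi_t\geq c_0\pi_*$, and no nonzero element of $\cE$ vanishes $\pi_*$-almost everywhere. Hence, for each $p$, the $L^p(\pi_t)$ and $L^2(\pi_*)$ norms are equivalent on $\cE$, uniformly in $t$. Fix a basis $(\varphi_a)$ of $\cE$. Multiplying its dual basis in $L^2(\pi_*)$ by $d\pi_*/d\pi_t$, we get uniformly bounded functions $\psi_a$ with $\int\varphi_a\psi_b\,d\pi_t=\delta_{ab}$.

(a) For real $P$, the bound $\|P\|_p\leq C\|P\|_2$ is the hypercontractivity of multilinear polynomials in independent ensembles \cite[Section 3]{MOO}. For tensors, apply it to the scalar product of $P$ with an independent standard Gaussian tensor, and integrate. H\"older's inequality then replaces $\|P\|_2$ by $\|P\|_1$.

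(b) The Hoeffding decomposition $P=\sum_SP_S$ only involves sets with $|S|\leq K$. We have $\|L_iP\|_2\leq C\|P-E_iP\|_2$ and $\sum_i\|P-E_iP\|_2^2\leq K\|P\|_2^2$. If the range of $L$ is centered, then $\sum_iL_iP_S=\sum_{i\in S}L_iP_S$ stays in the Hoeffding space indexed by $S$, and orthogonality gives the second bound.

(c) Let $L=\partial/\partial g$. It sends $\cE$ to bounded functions, so it is given on $\cE$ by the bounded kernel $\sum_a(L\varphi_a)(\omega)\psi_a(\omega')$. This kernel has integral $L1=0$ in $\omega'$. Therefore, for a small $c>0$, any signs $r_i$ and $s\in[0,1]$,
\[
\mathcal M_s=\prod_i\big(1+s(E_i-1+cr_iL_i)\big)
\]
is a Markov operator. Take independent symmetric signs. The average of $\mathcal M_s$ over the signs preserves the law of the sites. By Jensen's inequality, $\|\mathcal M_sP\|_p\leq\|P\|_p$, where the norm includes the expectation over the signs. Now $\mathcal M_sP$ is a polynomial of degree at most $K$ in $s$. We apply Markov's inequality and keep the part which is odd in the signs. This gives $\|\sum_ir_iL_iP\|_p\leq C\|P\|_p$. Finally, for a unit vector $x$,
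\[
|(DP)x|^2=E_r\Big|\sum_ir_i(L_iP)x\Big|^2\leq E_r\Big\|\sum_ir_iL_iP\Big\|^2 .
\]

(d) The frozen polynomial is the integral of $P$ in the site $i$ against the kernel $\sum_a\varphi_a(\zeta_i,g_i,y)\psi_a(\omega_i')$, which is bounded by $C(1+|y|)^K$.

For ordinary Gaussian polynomials, (a) follows from Nelson's hypercontractivity. For (c), let $g'$ be an independent copy of $g=(g_i)$. The trigonometric polynomial $s\mapsto P(g\cos s+g'\sin s)$ has constant $L^p$ norm. Bernstein's inequality gives $\|\sum_ig_i'\partial_iP\|_p\leq K\|P\|_p$, and we conclude as above.\fin

The next lemma is a variant of the classical decoupling arguments of \cite{BT,Kwa}.

\begin{lemma}\label{decoup}
Let $A_i$ be site polynomials of order $K$, with values in any normed space, such that $A_i$ does not depend on $\omega_i$. Let $\xi_i=\xi(\omega_i)$ be bounded and centered, and let $(\xi_i')$ be an independent copy of $(\xi_i)$. Then $\|\sum_i\xi_iA_i\|_p\leq C(K)\|\sum_i\xi_i'A_i\|_p$ for $p\geq1$.
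\end{lemma}

\noindent{\it Proof}. For $S\subset\{1,\ldots,n\}$, the law of $\sum_{i\in S}\xi_iE[A_i\,|\,\omega_j,\,j\notin S]$ is unchanged if $\xi_i$ is replaced by $\xi_i'$. After this replacement, the sum is a conditional expectation of $\sum_i\xi_i'A_i$. Average over a random set $S$ containing each index independently with probability $s$. In terms of Hoeffding components, the average is $s\,h(s)$, where
\[
h(s)=\sum_i\xi_i\sum_T(1-s)^{|T|}(A_i)_T .
\]
Thus $\|h(s)\|_p\leq2\|\sum_i\xi_i'A_i\|_p$ on $[1/2,1]$. Since $h$ has degree at most $K$, Lagrange interpolation bounds $h(0)=\sum_i\xi_iA_i$.\fin

We now give the integration by parts estimate. In it the map is measured in operator norm, and only the tensor $T$ is measured in Euclidean norm.

\begin{lemma}\label{ibp}
Let $g$ be a standard Gaussian vector of $\R^n$. Let $F:\R^n\to\R^k$ and $T:\R^n\to(\R^k)^{\otimes r}$ be smooth, with all derivatives of polynomial growth. Let $A:\R^k\to\R^n$ be the transposed Jacobian matrix of $F$, and set
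\[
\sigma=A^TA,\qquad w=1+\sum_{a=0}^r\big(\|D^aA\|+\|D^a\sigma\|\big).
\]
Assume that $T$ vanishes outside $\{\sigma\geq cI\}$, where $c>0$. There exist $p$ and $C$, depending only on $r$ and $c$, such that for every $\phi\in C_c^\infty(\R^k)$ bounded by $1$,
\[
\big|E\langle\nabla^r\phi(F),T\rangle\big|\leq C\,\|w\|_p^C\sum_{a=0}^r\|D^aT\|_p .
\]
\end{lemma}

\noindent{\it Proof}. Put $U=A\sigma^{-1}$ where $\sigma$ is invertible, so that $A^TU=I$. We have
\[
D(P_1P_2)=(DP_1)P_2+(P_1\otimes I)DP_2,\qquad D(\sigma^{-1})=-(\sigma^{-1}\otimes I)(D\sigma)\sigma^{-1}.
\]
Hence $\|D^aU\|\leq Cw^C$ on $\{\sigma\geq cI\}$, for $a\leq r$. Let $UT$ be obtained by applying $U$ to the last index of $T$. Applying an operator to one index of a tensor multiplies its Euclidean norm by at most the operator norm. So Leibniz's rule gives
\begin{equation}\label{UT}
|D^a(UT)|\leq Cw^C\sum_{b\leq a}|D^bT|,\qquad a\leq r.
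\end{equation}
Let $\delta$ be the Gaussian divergence, acting on the last index. By the chain rule,
\[
E\langle\nabla^r\phi(F),T\rangle=E\big\langle D\big(\nabla^{r-1}\phi(F)\big),UT\big\rangle=E\langle\nabla^{r-1}\phi(F),\delta(UT)\rangle .
\]
Meyer's inequalities \cite{Nua,Shi} state that, for $1<p<\infty$ and Hilbert-valued fields $V$,
\[
\sum_{b\leq a}\|D^b\delta(V)\|_p\leq C(a,p)\sum_{b\leq a+1}\|D^bV\|_p ,
\]
with no dependence on any dimension. The tensor $\delta(UT)$ also vanishes outside $\{\sigma\geq cI\}$. We repeat the operation $r$ times, using (\ref{UT}) and H\"older's inequality each time, and finish with $|\phi|\leq1$.\fin

All our lower bounds come from the following observation.

\begin{lemma}\label{lower}
Let $V$ and $V'$ be random vectors of $\R^k$, whose coordinates are polynomials of degree at most $K$ in $\X$ and in independent Gaussian variables, respectively. Let $h$ be a polynomial of degree at most $K$ with $E[h(V')]=0$ and $E[h(V')^2]\leq1$. Then, for every $\kappa>1$,
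\[
d_{TV}(V,V')\geq c(\mu,K,\kappa)\min\big(1,|E[h(V)]|\big)^\kappa .
\]
\end{lemma}

\noindent{\it Proof}. Write $\tau=d_{TV}(V,V')$. By Lemma \ref{poly}(a) and the Paley--Zygmund inequality, $|h(V)|\geq\frac12\|h(V)\|_2$ with probability at least some $c_1>0$. We may assume $\tau\leq c_1/2$. Then $|h(V')|\geq\frac12\|h(V)\|_2$ with probability at least $c_1/2$, which forces $\|h(V)\|_2\leq C$. So $h(V)$ and $h(V')$ are bounded in every $L^p$. Coupling $V$ and $V'$ so that they differ with probability $\tau$, we get $|E[h(V)]|\leq C\tau^{1/\kappa}$ from H\"older's inequality.\fin

In the sequel, $\eta:\R\to[0,1]$ is a fixed smooth function, equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$. Recall also that $2d_{TV}(U,V)$ is the supremum of $|E\phi(U)-E\phi(V)|$ over the functions $\phi\in C_c^\infty(\R^k)$ bounded by $1$.

\subsection{Proof of Theorem \ref{fourth}}

(a) We may assume that $\Delta=\Delta(F)\leq1$. We may also assume that $F$ is a polynomial in finitely many Gaussian variables $g_1,\ldots,g_n$. Indeed, one can condition on $n$ coordinates, restore the covariance inside each chaos, and use the lower semicontinuity of $d_{TV}$ as $n\to\infty$.

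Let $f_a$ be the kernel of $F_a$, let $A$ and $\sigma$ be as in Lemma \ref{ibp}, and let $\Lambda=\operatorname{diag}(d_1,\ldots,d_k)$. We have $\Delta=\sum_{a,b}({\rm Cov}(F_a^2,F_b^2)-2\delta_{ab})$. The product formula on Wiener chaos gives the standard estimates (see \cite{NR})
\begin{equation}\label{contr}
\sum_{a,b}\sum_r|f_a\otimes_rf_b|^2\leq\Delta,\qquad E|\sigma-\Lambda|^2\leq C(d)\,\Delta .
\end{equation}
Here $\otimes_r$ is the contraction of $r$ indices, and $r$ runs from $1$ to $\min(d_a,d_b)$, the case $r=d_a=d_b$ being omitted.

Set $B=4|\sigma-\Lambda|^2$, so that $\|B\|_p\leq C\Delta$ for each $p$. Take $\N$ independent of $F$, and put
\[
F_t=\sqrt t\,F+\sqrt{1-t}\,\N,\qquad h(t)=E[\phi(F_t)\eta(B)] .
\]
Since $F_a=\delta(DF_a)/d_a$, Gaussian integration by parts gives, for $0<t<1$,
\[
h'(t)=\frac12E\big[\eta(B)\langle\nabla^2\phi(F_t),\sigma\Lambda^{-1}-I\rangle\big]
+\frac1{2\sqrt t}E\big[\eta'(B)\langle\nabla\phi(F_t),\Lambda^{-1}A^TDB\rangle\big].
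\]
We apply Lemma \ref{ibp} to $F_t$, as a function of $(g,\N)$. Its matrix $t\sigma+(1-t)I$ is at least $I/2$ on $\{B\leq1\}$. Moreover $\|A\|^2\leq d+\sqrt B$, so Lemma \ref{poly}(c) shows that $w$ is bounded in each $L^p$, uniformly in $t$. The tensor-valued polynomials $\sigma\Lambda^{-1}-I$ and $\Lambda^{-1}A^TDB$ have $L^1$ norm at most $C\sqrt\Delta$; for the second one, use $|A^TDB|\leq\|A\|\,|DB|$. By Lemma \ref{poly}(a) and (c), the same bound holds for their derivatives in each $L^p$, also after multiplication by $\eta(B)$ or $\eta'(B)$. Hence $|h'(t)|\leq C\sqrt{\Delta/t}$. Since $E[1-\eta(B)]\leq2E[B]\leq C\Delta$, we conclude that $|E\phi(F)-E\phi(\N)|\leq C\sqrt\Delta$.

\medskip
(b) Assume again that $\Delta=\Delta(Q(\G))\leq1$. By (a), it suffices to apply Theorem \ref{main} to $Q/\sqrt d$ with $m=3$ and $q=1$, and to check that $\rho_1+\e_3^2\leq C\Delta$.

The polynomial $\Gamma-I$ has degree at most two in each variable. Expand it on the products of the functions $x_i$ and $x_i^2-1$. These functions are centered under every $\mu_t$, so the Hoeffding decomposition does not depend on $t$. The $L^2(\mu_t)$ norms are uniformly equivalent on their span. Therefore $\rho_1\leq CE|\Gamma(\G)-I|^2\leq C\Delta$, by (\ref{contr}). In particular $\|J\|$ is bounded in each $L^p$.

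The tensors $\sum_iv_i^{\otimes3}$ and $\sum_iv_i^{\otimes4}$ are obtained by applying $J$ to one index of $\sum_i{\bf e}_i\otimes v_i^{\otimes2}$ and to two indices of $\sum_i{\bf e}_i^{\otimes2}\otimes v_i^{\otimes2}$. Also $|v_i|\leq\|J\|$. So the bracket in (\ref{eps}) is at most $C(1+\|J\|^4)\sum_i|v_i|^4$, and Lemma \ref{poly}(a) gives
\[
\e_3^2\leq C\sum_i\big(E|v_i|^2\big)^2\leq C\sum_i\Big(\sum_a|f_a(i,\cdot)|^2\Big)^2 ,
\]
where $f_a$ is the kernel of $Q_a$. Finally, since $d\geq2$, (\ref{contr}) yields
\[
\sum_i\Big(\sum_a|f_a(i,\cdot)|^2\Big)^2\leq\sum_{i,j}\Big(\sum_a\langle f_a(i,\cdot),f_a(j,\cdot)\rangle\Big)^2=\sum_{a,b}|f_a\otimes_1f_b|^2\leq\Delta .
\]
\fin

\subsection{Proof of Corollary \ref{linear}}

Here the $v_i$ are the columns of $A$, so that $\Gamma=I$ and $\langle v_i,v_j\rangle=\Pi_{ij}\in[-1,1]$. Theorem \ref{main} gives
\begin{equation}\label{linup}
d_{TV}(A\X,\N)^2\leq C\Big(S+\sum_{i,j}\Pi_{ij}^{m+1}+\sum_i\Pi_{ii}^m\Big).
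\end{equation}
For the converse, let $H_m$ be the monic Hermite polynomial, and set
\[
h(x)=\sum_{i:\,v_i\neq0}|v_i|^mH_m\big(\langle v_i,x\rangle/|v_i|\big).
\]
The variable $h(\N)$ is centered, with variance $m!\,S$. The cumulants of $\mu$ of orders $3,\ldots,m-1$ vanish, and the $m$th one is some $\chi_m\neq0$. As $\langle v_i,A\X\rangle=\sum_j\Pi_{ij}X_j$, it follows that $E[h(A\X)]=\chi_mS$. By Lemma \ref{lower}, whatever the parity of $m$,
\begin{equation}\label{linlow}
d_{TV}(A\X,\N)\geq c\min(1,S)^{\kappa/2}.
\end{equation}
If $m$ is even, the last two sums in (\ref{linup}) are at most $S$. This proves (a).

For (b), $\Pi_{11}$ has the Beta law with parameters $k/2$ and $(n-k)/2$. Given $\Pi_{11}$, the vector $(\Pi_{1j})_{j\geq2}$ is uniform on a sphere of squared radius $\Pi_{11}(1-\Pi_{11})$. Hence $E[\Pi_{ii}^r]\leq C(k/n)^r$ and $E|\Pi_{ij}|^r\leq C(\sqrt k/n)^r$ for $i\neq j$. Put $O_r=\sum_{i\neq j}\Pi_{ij}^r$. For even $r\geq4$, we get $O_r\geq0$ and $E[O_r]\leq C(k/n)^{r/2}$. For odd $r\geq3$, invariance under sign changes of the coordinates shows that the terms indexed by distinct unordered pairs are orthogonal, so that $E[O_r^2]\leq Cn^{2-r}\to0$. If $k^m/n^{m-1}\to0$, the right side of (\ref{linup}) thus tends to zero in probability. Conversely, $\sum_i\Pi_{ii}=k$ and Jensen's inequality give $S\geq k^m/n^{m-1}+O_m$, and (\ref{linlow}) applies.\fin

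\subsection{Proof of Corollary \ref{wishart}}

(a) For Gaussian entries, ${\rm Var}(W_{ab}^2)=2+6/M$. The covariance of the squares of two distinct coordinates is $2/M$ if they share an index, and $0$ otherwise. So $\Delta(W(\G))=\ell(\ell-1)(2\ell-1)/M$, and the upper bound follows from Theorem \ref{fourth}(b). For the converse, take $h(x)=\binom\ell3^{-1/2}\sum_{a<b<c}x_{ab}x_{bc}x_{ac}$. Then $h(\N)$ is centered with variance one, while $E[h(W(\X))]=\big(\binom\ell3/M\big)^{1/2}$. Lemma \ref{lower} concludes.

\medskip
(c) Put $\alpha=\ell^{\frac{m+1}{m-1}}/M$. We may assume $\alpha\leq1$, so that $\ell\leq M$. We apply Theorem \ref{main} to $Q=W/\sqrt2$. The inputs are indexed by the pairs $(a,l)$, and
\[
2M\langle v_{al},v_{a'l'}\rangle=\sum_{b\neq a}x_{bl}x_{bl'}\quad\mbox{if }a=a',\qquad
2M\langle v_{al},v_{a'l'}\rangle=x_{a'l}x_{al'}\quad\mbox{if }a\neq a'.
\]
The $r$th moment of the first expression is $O(\ell^r)$ if $l=l'$. It is $O(\ell^{\lfloor r/2\rfloor})$ otherwise, since the summands are then independent and centered. For $r\geq3$, this gives
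\[
E_t\sum_{i,j}\langle v_i,v_j\rangle^r+E_t\sum_i|v_i|^{2r}\leq C\Big(\frac{\ell^{r+1}}{M^{r-1}}+\frac{\ell^{1+\lfloor r/2\rfloor}}{M^{r-2}}\Big).
\]
For $r=m+1$, both terms are at most $\ell^{m+1}/M^{m-1}=\alpha^{m-1}$. For $r=m$, the first term is $\alpha^{m-1}$. The second is at most $\alpha^{m-2}$, because $1+\lfloor m/2\rfloor\leq(m-2)(m+1)/(m-1)$. Thus $\e_m^2\leq C\alpha^{m-2}$.

Next, identify $c\in\R^k$ with a symmetric matrix $\hat c$ with zero diagonal, and let $\Sigma=xx^T/M$. Then $|c|^2=\frac12\tr\hat c^2$ and $\langle c,\Gamma c\rangle=\frac12\tr(\hat c\,\Sigma\,\hat c)$, whence $\|\Gamma-I\|\leq\|\Sigma-I\|$. We have, with $a_{2q+1}=a_1$,
\[
\tr(\Sigma-I)^{2q}=M^{-2q}\sum_{(a_j),(l_j)}\ \prod_{j=1}^{2q}\big(x_{a_jl_j}x_{a_{j+1}l_j}-\delta_{a_ja_{j+1}}\big).
\]
A term has nonzero expectation only if each column index occurs at least twice, and each edge of the closed walk $a_1,l_1,a_2,l_2,\ldots$ is used at least twice. Such a walk has at most $2q+1$ vertices, of which at most $q$ are columns. So there are $O(M^q\ell^{q+1})$ such terms, and
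\[
\rho_q\leq\ell^2\sup_tE_t\big[\tr(\Sigma-I)^{2q}\big]\leq C\ell^3(\ell/M)^q=C\ell^{3-\frac{2q}{m-1}}\alpha^q .
\]
The choice $q=2m$ gives $\rho_q\leq C\alpha^{2m}$, and (c) follows.

\medskip
(b) The upper bound is the case $m=3$ of (c). For the converse, take $h(x)=c\,\ell^{-1}\sum_{a<b}x_{ab}^3$. By symmetry under sign changes of the rows of $\G$, the variables $W_{ab}(\G)^3$ are centered and uncorrelated. Their variances are bounded, so $E[h(W(\G))^2]\leq1$ for a small constant $c$. On the other hand, $E[W_{ab}(\X)^3]=E[X_1^3]^2/\sqrt M$. So $E[h(W(\X))]$ is of order $\ell/\sqrt M$, and Lemma \ref{lower} concludes.\fin

\section{Proof of Theorem \ref{main}}

Write $\e=\e_m(Q)$ and $\rho=\rho_q(Q)$. We may assume that both are at most $1$. The inputs are realized by (\ref{split}), and $Q$, $v_i$, $J$, $\Gamma$ are evaluated at $z=(z_1,\ldots,z_n)$. All estimates are uniform in $t\in[0,1]$. We fix $\phi\in C_c^\infty(\R^k)$ bounded by $1$. The proof has seven steps.

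\medskip
{\bf Step 1: reductions}. By Lemma \ref{poly}(a), the nonnegative polynomial $\tr(\Gamma-I)^{2q}$ has $L^p$ norm at most $C\rho$ for each $p$. It dominates $\|\Gamma-I\|^{2q}$, so
\begin{equation}\label{Jbound}
\mbox{$\|J\|$ is bounded in each $L^p$, and }\max_i|v_i|\leq\|J\|.
\end{equation}
For $q'\geq q$ we have $\tr(\Gamma-I)^{2q'}\leq(\tr(\Gamma-I)^{2q})^{q'/q}$, hence $\rho_{q'}\leq C\rho$. We may therefore assume that $q\geq m-1$.

\medskip
{\bf Step 2: localization}. Let $\theta_i=\partial z_i/\partial g_i=\zeta_iu'(g_i)$ and $s_0=E[\theta_1^2]>0$. For the map $g\mapsto Q(z)$, the matrices of Lemma \ref{ibp} are
\[
A=\operatorname{diag}(\theta_i)\,J^T,\qquad\sigma=\sum_i\theta_i^2v_iv_i^T .
\]
Define the site polynomial $B=4^q\tr(\sigma/s_0-I)^{2q}$, and note that $\sigma\geq(s_0/2)I$ on $\{B\leq1\}$. We claim that
\begin{equation}\label{beta}
\beta:=\sup_t\|B\|_2\leq C(\rho+\e^2).
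\end{equation}
Indeed, $\sigma/s_0-\Gamma=\sum_i\xi_iv_iv_i^T$, where the $\xi_i=\theta_i^2/s_0-1$ are bounded and centered. By multilinearity, $v_i$ does not depend on $\omega_i$. We apply Lemma \ref{decoup} in the Schatten norm of order $2q$, and symmetrize. We then use the noncommutative Khintchine inequality \cite{LP}: for symmetric matrices $A_i$ and independent signs $r_i$,
\[
E\tr\Big(\sum_ir_iA_i\Big)^{2q}\leq C(q)\tr\Big(\sum_iA_i^2\Big)^q .
\]
The result is
\[
E_t\tr(\sigma/s_0-\Gamma)^{2q}\leq CE_t\tr(J\Lambda J^T)^q,\qquad\Lambda=\operatorname{diag}(|v_i|^2).
\]
For a unit vector $x$, H\"older's inequality gives $\langle x,J\Lambda J^Tx\rangle^q\leq\|J\|^{2q-2}\langle x,J\Lambda^qJ^Tx\rangle$. Summing over an eigenbasis of $J\Lambda J^T$, we get
\[
\tr(J\Lambda J^T)^q\leq\|J\|^{2q-2}\sum_i|v_i|^{2q+2}\leq\|J\|^{4q-2m}\sum_i|v_i|^{2m}.
\]
The expectation of the right side is at most $C\e^2$, by the Cauchy--Schwarz inequality, (\ref{Jbound}) and Lemma \ref{poly}(a). Hence $E_t[B]\leq C(\rho+\e^2)$, and (\ref{beta}) follows from Lemma \ref{poly}(a). In particular $\beta\leq C$.

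Let $K$ be the order of $B$, and put $R=K+2m$.

\medskip
{\bf Step 3: integration by parts}. Let $0\leq a,j\leq R$, and let $T$ be a site polynomial of bounded order with values in $(\R^k)^{\otimes a}$. We shall prove that
\begin{equation}\label{key}
\big|E_t\big[\eta^{(j)}(B)\langle\nabla^a\phi(Q),T\rangle\big]\big|\leq C\|T\|_1,
\end{equation}
and that, for each site $i$ and each $y\in\R$,
\begin{equation}\label{key2}
\big|E_t\big[\eta^{(j)}(B)\langle\nabla^a\phi(Q),T\rangle\,\big|\,y_i=y\big]\big|\leq C(1+|y|)^C\|T\|_1 .
\end{equation}
Condition on all the $\zeta_l$ and $y_l$, and apply Lemma \ref{ibp} to the tensor $\eta^{(j)}(B)T$, which vanishes outside $\{B\leq1\}$. The matrices $A$ and $\sigma$ are site polynomials, with $\|A\|\leq C\|J\|$. By (\ref{Jbound}) and Lemma \ref{poly}(c), $w$ is bounded in each $L^p$. By Lemma \ref{poly}(a) and (c), the derivatives $D^bB$ are bounded in each $L^p$, and $\|D^bT\|_p\leq C\|T\|_1$. Leibniz's rule gives $\|D^b(\eta^{(j)}(B)T)\|_p\leq C\|T\|_1$. Removing the conditioning with H\"older's inequality, we obtain (\ref{key}). The proof of (\ref{key2}) is the same, with Lemma \ref{poly}(d) applied to the derivatives of $A$, $\sigma$, $B$ and $T$.

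\medskip
{\bf Step 4: interpolation}. The signed measure $\lambda_1-\lambda_0=(\gamma-\mu)/(1-c_0)$ annihilates the polynomials of degree less than $m$. We claim that, for smooth $\psi$ with derivatives of polynomial growth,
\begin{equation}\label{taylor}
\int\psi\,d(\lambda_1-\lambda_0)=\sum_{r=m}^{R-1}c_r\int\psi^{(r)}d\lambda_t+\int\psi^{(R)}d\nu_t ,
\end{equation}
where the numbers $c_r=c_r(t)$ and each absolute moment of the signed measure $\nu_t$ are bounded uniformly in $t$. To see this, choose $c_m,\ldots,c_{R-1}$ successively so that (\ref{taylor}) holds without its last term for $\psi(y)=y^m,\ldots,y^{R-1}$. The difference between the left side and the sum then vanishes on all polynomials of degree less than $R$. Evaluating it on Taylor's formula for $\psi$ at $0$, with integral remainder of order $R$, produces $\nu_t$.

Set $H=\phi(Q)\eta(B)$ and $h(t)=E_t[H]$. From now on, $\partial_i$ stands for $\partial/\partial y_i$. Only the laws of the $y_i$ depend on $t$, and they are affine in $t$. Differentiating, and applying (\ref{taylor}) to $\psi(y)=E_t[H\,|\,y_i=y]$, we find
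\begin{equation}\label{deriv}
h'(t)=\sum_{r=m}^{R-1}c_r\,E_t\Big[\sum_i\partial_i^rH\Big]+\sum_i\int E_t[\partial_i^RH\,|\,y_i=y]\,d\nu_t(y).
\end{equation}
We have $\partial_iQ=\tilde v_i:=(1-\zeta_i)v_i$ and $\partial_i^2Q=0$. So $\partial_i^rH$ is a linear combination, with universal coefficients, of the terms
\begin{equation}\label{terms}
\eta^{(j)}(B)\,\big\langle\nabla^a\phi(Q),\tilde v_i^{\otimes a}\big\rangle\prod_{l=1}^j\partial_i^{r_l}B,\qquad a+r_1+\ldots+r_j=r,\quad r_l\geq1 .
\end{equation}
By Lemma \ref{poly}(b),
\begin{equation}\label{infB}
\sum_i\|\partial_i^rB\|_2^2\leq C\beta^2,\qquad1\leq r\leq R.
\end{equation}

\medskip
{\bf Step 5: the first sum in (\ref{deriv})}. We sum (\ref{terms}) over $i$ before using (\ref{key}). There are three cases.

{\it Case $j=0$.} The tensor is $T=\sum_i\tilde v_i^{\otimes r}$. Let $r_0$ be the even element of $\{m,m+1\}$. If $r\geq r_0$, then
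\[
|T|^2=\sum_{i,i'}\langle\tilde v_i,\tilde v_{i'}\rangle^r\leq\|J\|^{2(r-r_0)}\sum_{i,i'}\langle v_i,v_{i'}\rangle^{r_0},
\]
so $\|T\|_1\leq C\e$ by (\ref{Jbound}). Otherwise $r=m$, and we write
\[
T=(1-c_0)\sum_iv_i^{\otimes m}-\sum_i(\zeta_i-c_0)v_i^{\otimes m}.
\]
The first term has $L^2$ norm at most $\e$. By Lemma \ref{decoup}, the second has $L^2$ norm at most $C(E_t\sum_i|v_i|^{2m})^{1/2}\leq C\e$.

{\it Case $j\geq1$ and $(a,j)\neq(0,1)$.} The tensor is $T=\sum_ib_i\tilde v_i^{\otimes a}$, where $b_i=\prod_l\partial_i^{r_l}B$. Put $\mathcal S_r=(\sum_i(\partial_i^rB)^2)^{1/2}$. By (\ref{infB}) and Lemma \ref{poly}(a), $\|\mathcal S_r\|_p\leq C\beta$. If $a\geq1$, then $T$ is the image under $J^{\otimes a}$ of the diagonal tensor $\sum_ib_i(1-\zeta_i){\bf e}_i^{\otimes a}$, so that
\[
|T|\leq\|J\|^a\Big(\sum_ib_i^2\Big)^{1/2}\leq\|J\|^a\prod_l\mathcal S_{r_l}.
\]
If $a=0$ and $j\geq2$, the Cauchy--Schwarz inequality gives $|T|\leq\prod_l\mathcal S_{r_l}$. In both situations $\|T\|_1\leq C\beta$.

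{\it Case $(a,j)=(0,1)$.} Here we also sum over $r$. The contribution is
\[
E_t\Big[\phi(Q)\eta'(B)\sum_iL_iB\Big],\qquad L=\sum_{r=m}^{R-1}c_r\frac{\partial^r}{\partial y^r}.
\]
Lemma \ref{poly}(b) gives $\|\sum_i(L_i-E_iL_i)B\|_2\leq C\beta$. Let $E_i^0$ and $E_i^1$ denote the integration in $\omega_i$ with respect to $\pi_0$ and $\pi_1$. Since $B$ has degree less than $R$ in $y_i$, (\ref{taylor}) shows that $E_iL_iB=(E_i^1-E_i^0)B$. Now consider
\[
B_s=\prod_i\big(1+s(E_i^1-1)\big)B,\qquad0\leq s\leq1 .
\]
The operator in this formula resamples each site from $\pi_1$ with probability $s$. It turns the law $\pi_t$ into $\pi_{t+s(1-t)}$, so $\|B_s\|_2\leq\beta$ by Jensen's inequality. As $B_s$ has degree at most $K$ in $s$, Markov's inequality yields $\|\sum_i(E_i^1-1)B\|_2\leq2K^2\beta$. The same holds for $E_i^0$. Therefore $\|\sum_iL_iB\|_2\leq C\beta$.

Altogether, the first sum in (\ref{deriv}) is at most $C(\e+\beta)$ in absolute value.

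\medskip
{\bf Step 6: the second sum in (\ref{deriv})}. Put $\iota_i=\|v_i\|_2$ and $\beta_i=\sum_{r=1}^R\|\partial_i^rB\|_2$. These numbers are bounded by a constant. Moreover $\sum_i\iota_i^{2m}\leq\e^2$ by Jensen's inequality, and $\sum_i\beta_i^2\leq C\beta^2$ by (\ref{infB}). By (\ref{key2}), H\"older's inequality and Lemma \ref{poly}(a), the conditional expectation of a term (\ref{terms}) with $r=R$ is at most
\[
C(1+|y|)^C\,\iota_i^a\,\beta_i^j
\]
in absolute value. If $j\geq2$, then $\iota_i^a\beta_i^j\leq C\beta_i^2$. If $j\leq1$, the term vanishes unless $a\geq R-K=2m$, and then $\iota_i^a\beta_i^j\leq C\iota_i^{2m}$. We integrate against $|\nu_t|$ and sum over $i$. The second sum in (\ref{deriv}) is thus at most $C(\e^2+\beta^2)$ in absolute value.

\medskip
{\bf Step 7: conclusion}. By Steps 5 and 6, $|h'(t)|\leq C(\e+\beta)$ on $[0,1]$. The vector $z$ has the law of $\X$ for $t=0$ and the law of $\G$ for $t=1$. Since $E_t[1-\eta(B)]\leq2E_t[B]\leq2\beta$, we obtain from (\ref{beta}) that
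\[
|E\phi(Q(\X))-E\phi(Q(\G))|\leq|h(1)-h(0)|+4\beta\leq C(\e+\rho).
\]
The constant does not depend on $\phi$, and Theorem \ref{main} follows.\fin

\end{document}
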